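\documentclass{amsart}
\usepackage{amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Flat minimizers of nonlocal systems]{Rigidity of flat minimizers for anisotropic nonlocal equations and systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that asymptotically flat global minimizers for
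$$\cL u+\nabla W(u)=0, \qquad u:\R^n\to\R^m,$$
are one-dimensional. Here $\cL$ is an anisotropic stable operator of order $2s\in[1,2)$, and $W$ is a multi-well potential whose optimal transition profile is unique, nondegenerate and does not split. For such potentials with two wells and $\cL=(-\triangle)^s$, all global minimizers are one-dimensional when $n\le 7$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the symmetry of energy minimizing solutions $u:\R^n\to\R^m$, $n\ge2$, of
\be\label{eq}
\cL u+\nabla W(u)=0,\qquad \cL u(X)=PV\int_{\R^n}\big(u(X)-u(Y)\big)K(X-Y)\,dY,
\ee
where $\cL$ has order $2s$ and $s\in[\frac12,1)$.

For a scalar double well potential and $\cL=(-\triangle)^s$, Savin showed that a minimizer with an asymptotically flat interface depends on one variable. He treated $s=1$ in \cite{S1}, $s\in(\frac12,1)$ in \cite{S2} and $s=\frac12$ in \cite{S3}. For $s<\frac12$ the corresponding theorem is due to Dipierro, Serra and Valdinoci \cite{DSV}, and it covers a class of anisotropic kernels. The arguments in \cite{S2,S3} depend on the extension problem and on the comparison principle. The first is not available for general anisotropic kernels, such as those of order one in the Peierls--Nabarro model of dislocations, and the second fails for systems. We remove both restrictions.

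We assume that $K$ is even, homogeneous of degree $-n-2s$, and bounded between two positive constants on the unit sphere. When $s=\frac12$ we also assume that it is continuous there. The symbol of $\cL$ is
$$A(\xi)=c_s\int_{S^{n-1}}|\xi\cdot\theta|^{2s}K(\theta)\,d\theta.$$
The potential $W\in C^2(\R^m)$ is nonnegative and $D^2W>0$ at each of its zeros, which we call wells. The energy is
$$J(u,\Omega)=\frac14\iint_{\R^{2n}\setminus(\Omega^c)^2}|u(X)-u(Y)|^2K(X-Y)\,dXdY+\int_\Omega W(u)\,dX .$$
A \emph{global minimizer} is a bounded map of locally finite energy that minimizes $J(\cdot,\Omega)$, for each ball $\Omega$, among bounded maps equal to it outside $\Omega$.

Fix two wells $a_-\ne a_+$. A \emph{layer} is a global minimizer $g:\R\to\R^m$ for the operator $(-\p_t^2)^s$ with $g(\pm\infty)=a_\pm$. It generates the solutions
$$G(X)=g(\xi\cdot X-b),\qquad A(\xi)=1,\quad b\in\R,$$
of \eqref{eq}, which we call \emph{planar layers}. For two wells $a,a'$ let $\sigma(a,a')$ be the infimum of the one-dimensional energy among maps with limits $a$, $a'$ if $s>\frac12$. If $s=\frac12$ this energy diverges logarithmically, and we set $\sigma(a,a')=|a-a'|^2$. Our hypotheses involve only the one-dimensional problem.

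\smallskip
(H1) There is a layer $g$, it is unique up to translations, and the kernel of $(-\p_t^2)^s+D^2W(g)$ in $L^2$ is spanned by $g'$.

(H2) $\sigma(a_-,a_+)<\sum_{i=1}^j\sigma(a_{i-1},a_i)$ for every chain $a_-=a_0,\dots,a_j=a_+$ of distinct wells with $j\ge2$.
\smallskip

The second condition is void when there are only two wells. The main result is the following.

\begin{thm}\label{TM}
Assume (H1), (H2), and let $u$ be a global minimizer in $\R^n$ which is asymptotically flat. Then $u$ is a planar layer.
\end{thm}

Here $u$ is called asymptotically flat if there are $l_k\to\infty$ and unit vectors $\nu_k$ with
\be\label{flat}
\fint_{\{|X|<l_k\}}\big|u-a_{\operatorname{sign}(\nu_k\cdot X)}\big|\,dX\to0 .
\ee

For a scalar double well both hypotheses hold automatically, and the theorems of \cite{S2,S3} extend to all the kernels above.

\begin{thm}\label{Tscalar}
Let $m=1$, let $W>0$ in $(-1,1)$ have wells at $\pm1$, and let $u$ be a global minimizer with $|u|\le1$. If
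$\{u=0\}\cap\{|X|<l_k\}\subset\{|\nu_k\cdot X|\le o(l_k)\}$
for some $l_k\to\infty$ and unit vectors $\nu_k$, then $u$ is one-dimensional.
\end{thm}

In low dimensions no flatness assumption is needed.

\begin{thm}\label{Tlow}
Assume that $W$ has exactly two wells and satisfies (H1). Then every global minimizer is a constant or a planar layer, provided that either

a) $\cL=(-\triangle)^s$ and $n\le7$, or

b) $K$ is smooth on the unit sphere and $n\le3$.
\end{thm}

Condition (H1) is stable under perturbations of $W$, so it holds for an open set of fully coupled potentials with no symmetry or cooperative structure, see Remark \ref{open}. A uniqueness assumption is natural. For $s=1$, Alama, Bronsard and Gui \cite{ABG} and Schatzman \cite{Sc} used two different layers to build asymptotically flat solutions that depend on two variables.

For local systems, Sandier and Sternberg \cite{SS} proved the analogue of Theorem \ref{TM} when $n=m=2$, and Alikakos and Fusco \cite{AF} obtained rigidity results for symmetric minimizers. Fazly and Sire \cite{FS} studied fractional systems with a sign structure in low dimensions. For scalar anisotropic equations of order one, one-dimensional symmetry was proved by Dong and Gao \cite{DG} for stable solutions in the plane, and by Gao, Liu and Liu \cite{GLL} for solutions that are periodic along the interface. We are not aware of an earlier flatness theorem in general dimension for nonlocal systems, or for anisotropic kernels with $s\ge\frac12$.

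The proof follows De Giorgi's method of harmonic approximation. A variational proof of the theorem in \cite{S1} was first given by Wang \cite{W}. We borrow from the work of De Philippis, Halavati and Pigati \cite{DHP} on the abelian Higgs model the plan of combining a stability inequality on slices, a center of mass for each slice, and a comparison argument. Viewing $u$ as a map into a space of profiles goes back to \cite{ABG,Sc,AF}.

Three points are specific to our setting. First, after a linear change of variables the nonlocal energy splits exactly into the energies of the vertical slices and a nonnegative horizontal form. This uses the convexity of $A$, hence $s\ge\frac12$. Second, when $s=\frac12$ the energy is spread over all scales and no logarithm can be lost. We therefore need a stability inequality that remains sharp for profiles far from $g$ (Proposition \ref{coer}). Third, we cannot cut off a solution linearly, since this has a cost proportional to the flatness and not to its square. We cut off the height of the interface and the shape of the profile separately (Lemma \ref{flatten}).

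Section 2 treats the one-dimensional problem and Section 3 the splitting of the energy. Section 4 contains the energy and density estimates. In Section 5 we show that the height of a flat interface is close to an affine function, and in Section 6 we deduce the improvement of flatness and the three theorems.

\section{One-dimensional profiles}

We begin with notation. Let $d=n-1$ and write $X=(x,t)\in\R^d\times\R$. Balls in $\R^d$ and $\R^n$ are denoted by $B_r$ and $\cB_r$, and $\delta_zf=f(\cdot+z)-f$. Set
$$\Lambda(r)=\int_0^r(1+t)^{-2s}dt,\qquad \Psi(p)=\sqrt{1+p^2}-1\sim\min\{p^2,|p|\}.$$
The function $\Lambda$ is concave and $\Psi$ is convex. We often use that $R^{1-2s}=o(\Lambda(R))$ and $\Lambda(\rho R)/\Lambda(R)\to1$ as $R\to\infty$, for fixed $\rho>0$.

For a function $f$ of $t$ we let $f_b=f(\cdot-b)$, we write $\|f\|$ for its $L^2$ norm, and
$$[f]^2=\int|\xi|^{2s}|\hat f|^2d\xi,\qquad [f]_r^2=\int\min\{1,r^2\xi^2\}|\hat f|^2d\xi,$$
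$$\|f\|_r^2=\frac1r\iint\Big(1+\frac{(t-t')^2}{r^2}\Big)^{-\frac{n+2s}2}f(t)\cdot f(t')\,dtdt'=\int\mu(r\xi)|\hat f|^2d\xi .$$
The kernel here is smooth and is a superposition of Gaussians, so $\mu$ is positive, decreasing in $|\xi|$ and rapidly decaying. Thus $\|\cdot\|_r$ comes from a scalar product $\langle\cdot,\cdot\rangle_r$, it is nonincreasing in $r$, and
\be\label{norms}
\begin{gathered}
\|f\|_r\le C\min\{\|f\|,\,r^{-1/2}\|f\|_{L^1}\},\qquad \|f\|^2\le C(\|f\|_r^2+[f]_r^2),\\
r\|f'\|_r\le C[f]_r,\qquad \int_0^\infty[f]_r^2\,r^{-1-2s}dr=C[f]^2 .
\end{gathered}
\ee

We assume (H1), (H2) from now on. Fix $M$ such that $g$ and the minimizers under consideration take values in $\{|p|\le M\}$, and let $\Sigma$ be the finite set of wells in this ball. There $W\sim\dist(\cdot,\Sigma)^2$. Constants $c,C$ depending only on $n,m,s,K,W,a_\pm,M$ are called universal. Choose $c_0>0$ so that the balls of radius $2c_0$ around the points of $\Sigma$ are disjoint and $W$ is uniformly convex in each. For $a\in\Sigma$ fix a Lipschitz function $\Phi_a:\R^m\to[0,1]$ that equals $1$ within distance $c_0$ of $a$ and $0$ within distance $c_0$ of $\Sigma\setminus\{a\}$.

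By the Schauder estimates for stable operators \cite[Theorem 1.1]{RS}, solutions of \eqref{eq} with $|u|\le M$ are uniformly bounded in $C^{\gamma}(\R^n)$ for each $\gamma<1+2s$.

\begin{lem}\label{decay}
a) If $u$ solves \eqref{eq}, $a\in\Sigma$ and $|u-a|\le c_0$ in $\cB_r(X)$, then $|u(X)-a|\le Cr^{-2s}$.

b) $|g-a_\pm|\le C|t|^{-2s}$ for $\pm t>0$, $\ |g'|\le C(1+|t|)^{-1-2s}$, and $g'\in H^1$.
\end{lem}

\begin{proof}
At points of $\cB_r(X)$ where $f=|u-a|>0$ we have $\cL f\le f^{-1}(u-a)\cdot\cL u\le-cf$. Let $\chi\ge0$ be smooth at scale $r$, with $\chi(X)=0$ and $\chi=2M$ outside $\cB_{r/2}(X)$. At a positive maximum of $f-\chi$ we get $cf\le-\cL\chi\le Cr^{-2s}$. This proves a) and the first bound in b).

Similarly, for $0<b\le1$ the function $f=|\delta_bg|/b$ satisfies $(-\p_t^2)^sf\le-cf$ where $f>0$ and $|t|$ is large. The function $\phi=(1+t^2/r^2)^{-\frac12-s}$ satisfies $|(-\p_t^2)^s\phi|\le Cr^{-2s}\phi$. So for $r$ and then $C$ large, $f-C\phi$ has no positive maximum. This bounds $g'$. Finally $(-\p_t^2)^sg'=-D^2W(g)g'\in L^2$.
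\end{proof}

In particular $\widehat{g'}$ is bounded, continuous and nonzero at the origin. Since $|\widehat{g_b-g}|=2|\xi^{-1}\sin(b\xi/2)|\,|\widehat{g'}|$, we obtain for $r\ge1$
\be\label{gb}
\begin{gathered}
\|g_b-g\|_r^2\sim r\Psi(b/r),\qquad [g_b-g]_r^2\le Cr,\qquad [g_b-g]^2\le C\Lambda(|b|),\\
\|g_b-g\|_{H^1}^2\le C\Psi(b),\qquad \|g_b-g\|_{L^1}\le C|b| .
\end{gathered}
\ee

A \emph{profile} is a map $v\in g+H^s(\R)$ with $|v|\le M$. We set $P(v)=\int W(v)\,dt$ and
$$\cV(v)=\frac12[v-g]^2+\int W(v)-W(g)-\nabla W(g)\cdot(v-g)\,dt .$$
If $v-g$ has compact support this is the difference between the energies of $v$ and $g$, so $\cV\ge0$ by density. Replacing $g$ by $g_b$ in the definition changes $\cV$ by a constant, because of the equation. The constant is $0$ since both functionals have minimum $0$. Hence $\cV$ is translation invariant, and by (H1) it vanishes only at translates of $g$. Since $D^2W$ is locally bounded, for $b\in\R$ and $\zeta\in[0,1]$
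\be\label{Vup}
\begin{gathered}
\cV(v)\le C\|v-g_b\|_{H^s}^2,\\
\cV(\zeta v_1+(1-\zeta)v_2)\le\cV(v_1)+\cV(v_2)+C\zeta(1-\zeta)\|v_1-v_2\|^2 .
\end{gathered}
\ee

The \emph{height} of a profile and its deviation from a layer are
$$h=h(v)=\int\Phi_{a_+}(g)-\Phi_{a_+}(v)\,dt,\qquad w=v-g_h,\qquad \ell=\|w\|^2 .$$
Notice that $h(g)=0$ and $h(v_b)=h(v)+b$. Where $\dist(v_1,\Sigma)\le c_0/2$ we have $|\Phi_{a_+}(v_1)-\Phi_{a_+}(v_2)|\le C|v_1-v_2|^2$, and the remaining set has measure at most $CP(v_1)$. Therefore
\be\label{h1}
|h(v_1)-h(v_2)|\le C\|v_1-v_2\|^2+CP(v_1)^{1/2}\|v_1-v_2\| .
\ee
Taking $v_1=g_b$ gives $\Psi(h-b)\le C\|v-g_b\|^2$, and so $\ell\sim\min_b\|v-g_b\|^2$ by \eqref{gb}.

\begin{prop}[Stability of the layer]\label{coer}
Every profile satisfies
$$\Lambda(\ell)+[w]^2\le C\,\cV(v),\qquad P(v)\le C(1+\cV(v)).$$
\end{prop}

We prove this at the end of the section. Its main consequence is a comparison of heights at every scale.

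\begin{lem}\label{two}
Let $d_r(v)=\min\{\ell,r\}+[w]_r^2+\cV(v)$. Then
\be\label{dr}
\int_1^\infty d_r(v)\,r^{-1-2s}dr\le C\,\cV(v),
\ee
and for any two profiles and any $r\ge1$
$$r\,\Psi\Big(\frac{h_1-h_2}r\Big)\le C\big(\|v_1-v_2\|_r^2+d_r(v_1)+d_r(v_2)\big).$$
\end{lem}

\begin{proof}
We have $\int_1^\infty\min\{\ell,r\}r^{-1-2s}dr\le C\Lambda(\ell)$, so \eqref{dr} follows from \eqref{norms} and Proposition \ref{coer}. If $\ell_1,\ell_2\le r$, the second inequality follows from \eqref{gb} and $g_{h_1}-g_{h_2}=v_1-v_2-w_1+w_2$. Otherwise $d_r(v_1)+d_r(v_2)\ge r$. Then $r\Psi((h_1-h_2)/r)\le|h_1-h_2|$, and by \eqref{h1}, \eqref{norms}, \eqref{gb}
$$|h_1-h_2|\le C\big(\|v_1-v_2\|^2+P(v_1)\big)\le C\big(\|v_1-v_2\|_r^2+[w_1]_r^2+[w_2]_r^2+r+\cV(v_1)\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{coer}]
{\it Step 1: if $s=\frac12$ then $\log(1+\ell)\le C(1+\cV(v))$.}

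Write $P=P(v)$, $\sigma=|a_+-a_-|^2$, and let $\chi(t)\in\Sigma$ be a well closest to $v(t)$. Then $\|v-\chi\|^2\le CP$, and $\chi=a_\pm$ on $\{\pm t>0\}$ outside a set of finite measure. Given $\tau>0$, for a.e.\ $t$ the sequence $\chi(t+j\tau)$, $j\in\mathbb Z$, goes from $a_-$ to $a_+$ with finitely many jumps. Call a jump irregular unless it is from $a_-$ to $a_+$. If there are $i$ irregular jumps, the sum of the squares of all jumps lies between $\sigma+ci$ and $\sigma+Ci$. For the lower bound one removes loops until the wells are distinct and applies (H2). Integrating in $t\in[0,\tau)$ we get
$$\sigma\tau+cN(\tau)\le\|\delta_\tau\chi\|^2\le\sigma\tau+CN(\tau),$$
where $N(\tau)$ is the measure of the set of $t\in\R$ for which $\chi(t)\to\chi(t+\tau)$ is an irregular jump.

Let $\tau_0=1+P$. Since $\|\delta_\tau v\|\ge\|\delta_\tau\chi\|-C\sqrt P$ and $\|\delta_\tau g\|\le\sqrt{\sigma\tau}+C$,
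$$\|\delta_\tau v\|^2-\|\delta_\tau g\|^2\ge cN(\tau)-C\sqrt{\tau_0\tau}\qquad\mbox{for }\tau\ge\tau_0 .$$
For $\tau\le\tau_0$ the left side is at least $-C\min\{\tau,\tau^2\}$. Its integral against $\tau^{-2}d\tau$ is a positive multiple of $\cV(v)-P+P(g)$. Absorbing the resulting term $C\log\tau_0$ in $P$, we find
\be\label{PN}
P+\int_{\tau_0}^\infty N(\tau)\,\tau^{-2}d\tau\le C(1+\cV(v)).
\ee

We claim that if $r\ge\tau_0$ and $\int_r^{3r}N\le r^2/10$, then $\ell\le Cr$. Choose $\tau\in[r,3r]$ with $N(\tau)\le\tau/20$, and let $f_\pm(t)$ be the proportion of $[t,t+\tau]$ on which $\chi=a_\pm$. Only irregular jumps contribute to $(f_+')_-$ and to $|(f_++f_-)'|$, so both have integral at most $1/20$. If $f_+(b)=\frac12$, it follows that $f_+\ge\frac25$ on $(b,\infty)$ and $f_-\ge\frac25$ on $(-\infty,b)$. Hence $\fint_0^\tau|\delta_{\tau'}\chi(t)|^2d\tau'\ge c$ whenever $\chi(t)\ne a_{\operatorname{sign}(t-b)}$. As $\tau'\mapsto\|\delta_{\tau'}\chi\|$ is even and subadditive, the set of such $t$ has measure at most
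$$C\sup_{|\tau'|\le3r}\|\delta_{\tau'}\chi\|^2\le C\fint_r^{3r}\|\delta_{\tau'}\chi\|^2d\tau'\le Cr .$$
Thus $\|v-g_b\|^2\le Cr$, as claimed. Consequently each interval $[r,3r]$ with $\tau_0\le r\le c\ell$ contributes at least $c$ to the integral in \eqref{PN}, and Step 1 follows.

\smallskip
{\it Step 2: if $\cV(v_k)\to0$, then along a subsequence $\|v_k-g_{b_k}\|_{H^s}\to0$ for some $b_k$.}

First we check that $\ell(v_k)$ is bounded along a subsequence. For $s=\frac12$ this is Step 1. For $s>\frac12$ the energy of $v_k$ is $\sigma(a_-,a_+)+\cV(v_k)$, so the $v_k$ are uniformly H\"older continuous and $\{\dist(v_k,\Sigma)\ge c_0\}$ is covered by a bounded number of unit intervals. Along a subsequence this set splits into $j$ clusters of bounded diameter whose mutual distances diverge. Around the clusters $v_k$ converges to nonconstant maps that connect consecutive wells of a chain from $a_-$ to $a_+$. By Fatou's lemma their total energy is at most $\sigma(a_-,a_+)$. Loops have positive energy, so (H2) gives $j=1$. On the two sides of the single cluster $|v_k-a_\pm|^2\le CW(v_k)$, and $\ell(v_k)$ is bounded.

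After translations, $v_k-g$ is bounded in $L^2$, hence in $H^s$, and we may assume that it converges weakly and a.e. In
\be\label{VP}
\cV(v_k)=\frac12[v_k-g]^2+P(v_k)-P(g)-\int\nabla W(g)\cdot(v_k-g)
\ee
the first two terms are lower semicontinuous and the last one is continuous, since $\nabla W(g)\in L^2$. So the limit of $v_k$ is some $g_b$, and the first two terms converge. This gives $[v_k-g_b]\to0$, hence $v_k-g_b\to0$ in $L^4$ by interpolation, and $W(v_k)\to W(g_b)$ in $L^1$. For large $|t|$ we have $|v_k-g_b|^2\le C(W(v_k)+W(g_b)+|v_k-g_b|^4)$. Therefore $\|v_k-g_b\|\to0$.

\smallskip
{\it Step 3.} If $\cV(v)$ is small and $b$ minimizes $\|v-g_b\|$, then $v-g_b$ is orthogonal to $g_b'$ and, by Step 2, small in $H^s$. The operator in (H1) is nonnegative and its essential spectrum lies in $[c,\infty)$, since $D^2W(a_\pm)>0$. Taylor's formula and $H^s\subset L^3$ then give $\cV(v)\ge c\|v-g_b\|^2$. Thus $\cV(v)\ge c\min\{\ell,1\}$ for all profiles, and together with Step 1 this proves $\Lambda(\ell)\le C\cV(v)$.

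If $\ell\le1$ then $\frac12[w]^2\le\cV(v)+C\ell$ and $P(v)\le C$. If $\ell\ge1$ we use \eqref{VP} with $g_h$ in place of $g$, and split the integral at $|t-h|=\ell$:
$$\frac12[w]^2+P(v)\le\cV(v)+C+C\int(1+|t-h|)^{-2s}|w|\,dt\le\cV(v)+C\Lambda(\ell).\qedhere$$
\end{proof}

\begin{rem}\label{open}
Suppose that $W$ has two wells, satisfies (H1), and $p\cdot\nabla W(p)>0$ for $|p|\ge M$. An example is $\frac14(1-p_1^2)^2+p_2^2+\dots+p_m^2$. Let $\tilde W$ have the same wells and the same sign property, and be $C^2$ close to $W$ in $\{|p|\le M\}$. The layers of $\tilde W$ are the profiles minimizing $\cV(v)+\int(\tilde W-W)(v)$. By Proposition \ref{coer} the added term is at most a small multiple of $1+\cV(v)$. So, up to translations, the minimization takes place in a small $H^s$ neighborhood of $g$ in $g+(g')^\perp$, where the functional is uniformly convex. Hence $\tilde W$ satisfies (H1).
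\end{rem}

\section{Slicing the energy}

The symbol $A$ is $C^2$ away from the origin. Indeed, for $|\xi|=1$ its Hessian is a positive multiple of
$$\int_{S^{n-1}}|\xi\cdot\theta|^{2s-2}\,\theta\otimes\theta\,K(\theta)\quad\mbox{if }s>\tfrac12,\qquad\int_{S^{n-1}\cap\xi^\perp}\theta\otimes\theta\,K(\theta)\quad\mbox{if }s=\tfrac12 .$$
In both cases it is positive definite on the tangent spaces of $\{A=1\}$. Given $\xi_0$ with $A(\xi_0)=1$, choose a matrix $T$ with $Te_n=\xi_0$ whose other columns span the tangent space at $\xi_0$ and are orthonormal for $D^2A(\xi_0)/2s$. In the variables $T^tX$ we have $\xi_0\cdot X=t$, and the new symbol $A\circ T$, which we call $A$ again, satisfies
\be\label{normal}
A(e_n)=1,\qquad\nabla_{\xi'}A(e_n)=0,\qquad D^2_{\xi'}A(e_n)=2sI,\qquad\xi=(\xi',\xi_n).
\ee
We call such coordinates \emph{normalized}. The matrices $T$ form a compact family, so the new kernels satisfy our assumptions with uniform constants and $D^2A$ has a uniform modulus of continuity on the sphere. In normalized coordinates define
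$$D(\xi)=A(\xi)-|\xi_n|^{2s},\qquad D_0(\xi)=|\xi|^{2s}-|\xi_n|^{2s}\sim|\xi'|^2|\xi|^{2s-2}.$$

\begin{lem}\label{symb}
We have $cD_0\le D\le CD_0$, and for every $\eta>0$
$$|D-D_0|\le\Big(\eta+C_\eta\frac{|\xi'|}{|\xi|}\Big)D_0,\qquad|\xi_n|\,|\nabla_{\xi'}(D-D_0)|\le\eta|\xi_n|^sD_0^{1/2}+C_\eta D_0 .$$
\end{lem}

\begin{proof}
For $\xi_n\ne0$, \eqref{normal} gives $D(\xi)=A(\xi)-A(0,\xi_n)-\xi'\cdot\nabla_{\xi'}A(0,\xi_n)$. This is the integral against $K(\theta)d\theta$ of a quantity which is nonnegative, because $|\xi\cdot\theta|^{2s}$ is convex in $\xi$. For a suitable constant $K$ the same integral equals $D_0$, so $D\sim D_0$.

The function $D-D_0=A-|\xi|^{2s}$ is $C^2$ on the sphere, and it vanishes at $\pm e_n$ together with its first two derivatives in $\xi'$. The other two bounds follow from Taylor's formula and homogeneity.
\end{proof}

For $f\in H^s(\R^n)$ let $Q(f)=\frac12\int D|\hat f|^2$ and $Q_0(f)=\frac12\int D_0|\hat f|^2$, and use the same letters for the bilinear forms. We write $f(x)$ for the slice $f(x,\cdot)$. Since $D_0(\xi)=c\int(1-\cos\xi'\cdot z)\,\mu(|z|\xi_n)\,|z|^{-d-2s}dz$, the function $D_0^{1/2}$ is subadditive in $\xi'$, and
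\be\label{Q0}
Q(f)\sim Q_0(f)=c\iint_{\R^d\times\R^d}\frac{\|\delta_zf(x)\|_{|z|}^2}{|z|^{d+2s}}\,dzdx .
\ee

If $v$ is bounded and $v-g(t)\in H^s(\R^n)$, we define its \emph{excess} as
\be\label{slice}
\begin{aligned}
\cE(v)&=\frac12\int A\,|\widehat{v-g}|^2d\xi+\int W(v)-W(g)-\nabla W(g)\cdot(v-g)\,dX\\
&=Q(v-g)+\int_{\R^d}\cV(v(x))\,dx .
\end{aligned}
\ee
When $v-g$ is supported in a ball $\Omega$, the first line equals $J(v,\Omega)-J(g,\Omega)$. The second line is nonnegative, so planar layers are global minimizers.

Let $|v|\le M$ and let $h(x)$, $w(x)$, $\ell(x)$ be the quantities of Section 2 for the profile $v(x)$. For a range $\varrho\ge1$ we define the densities
\begin{align*}
e_v^\varrho(x)&=\cV(v(x))+\int_{|z|\le\varrho}\|\delta_zv(x)\|^2_{|z|}\,|z|^{-d-2s}dz,\\
y_h^\varrho(x)&=\int_{|z|\le\varrho}\Psi\Big(\frac{\delta_zh(x)}{1+|z|}\Big)(1+|z|)^{1-d-2s}dz .
\end{align*}
Lemma \ref{two} with $r=1+|z|$ shows that for any measurable $U\subset\R^d$
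\be\label{ye}
\int_Uy_h^\varrho\le C\int_{U+B_\varrho}e_v^\varrho .
\ee

Conversely, we can build a map of controlled excess from any height function. Fix a standard mollifier $\omega$ supported in $B_1$.

\begin{lem}\label{build}
For $k:\R^d\to\R$ bounded let $\bar v(x)=\int\omega(z)\,g_{k(x+z)}\,dz$. Then
$$\|\bar v(x)-g_{k(x)}\|^2\le Cy_k^\varrho(x),\qquad\int_Ue_{\bar v}^\varrho\le C\int_{U+B_1}y_k^\varrho .$$
\end{lem}

\begin{proof}
Since $\int\nabla\omega=0$, by \eqref{gb}
$$\|\bar v(x)-g_{k(x)}\|_{H^1}^2+\|\nabla_x\bar v(x)\|^2\le C\int_{B_1}\Psi(\delta_zk(x))\,dz\le Cy_k^\varrho(x).$$
This controls $\cV(\bar v(x))$, by \eqref{Vup}, and the part $|z|\le1$ of $e_{\bar v}^\varrho$. For $|z|\ge1$ we use Jensen's inequality and $\|\delta_zg_k\|^2_{|z|}\le C|z|\Psi(\delta_zk/|z|)$.
\end{proof}

\section{Energy and density estimates}

The results of this section are versions for systems of those of Savin and Valdinoci \cite{SV1,SV2}. They hold both in the original and in normalized coordinates. Let
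$$j_u^\varrho(X)=W(u(X))+\frac14\int_{|Z|\le\varrho}|\delta_Zu(X)|^2K(Z)\,dZ .$$
Fix a smooth nonincreasing $\kappa_0$ with $\kappa_0=1$ on $(-\infty,0]$ and $\kappa_0=0$ on $[1,\infty)$. For the cutoff $\zeta=\kappa_0(|X|-r)$ we have $\int_\R|\delta_Z\zeta|^2dr\le C\min\{|Z|,|Z|^2\}$. Hence, if $I$ is an interval of length $\varrho\ge2$, then at every point
\be\label{wall}
\fint_IS_\zeta\,dr\le C\frac{\Lambda(\varrho)}\varrho,\qquad S_\zeta:=\zeta(1-\zeta)+\int_{|Z|\le\varrho}|\delta_Z\zeta|^2|Z|^{-n-2s}dZ .
\ee
The same is true in $\R^d$, with $d$ in place of $n$.

\begin{lem}\label{glue}
Let $u$ be a global minimizer and $u'$ a Lipschitz map with $|u'|\le M$. Let $R\ge\varrho\ge2$, $0<\eta<1$ and $\cB'=\cB_{R+4\varrho}$. Then
\begin{align*}
\int_{\cB_R}j_u^\varrho\le{}&\int_{\cB'}\big((1+\eta)j_{u'}^\varrho+\eta j_u^\varrho\big)+\frac{C\Lambda(\varrho)}{\eta\varrho}\int_{\cB'\setminus\cB_R}|u-u'|^2\\
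&+C\int_{\cB'}\int_{|Z|>\varrho}\frac{|u-u'|^2(X)+|\delta_Zu(X)|^2}{|Z|^{n+2s}}\,dZdX .
\end{align*}
\end{lem}

\begin{proof}
We compare $u$ with $\tilde u=u+\zeta(u'-u)$, where $r\in[R+\varrho,R+2\varrho]$. If a bar denotes the mean of the values at $X$ and $X+Z$, then
$\delta_Z\tilde u=(1-\bar\zeta)\delta_Zu+\bar\zeta\delta_Zu'+\delta_Z\zeta\,\overline{(u'-u)}$. Hence
\begin{align*}
|\delta_Z\tilde u|^2&\le(1+\eta)\big((1-\bar\zeta)|\delta_Zu|^2+\bar\zeta|\delta_Zu'|^2\big)+2\eta^{-1}|\delta_Z\zeta|^2\,\overline{|u'-u|^2},\\
W(\tilde u)&\le(1-\zeta)W(u)+\zeta W(u')+C\zeta(1-\zeta)|u-u'|^2 .
\end{align*}
We use the first bound for pairs with $|Z|\le\varrho$ that meet the support of $\zeta$. The pairs with $|Z|>\varrho$ change the energy by at most the last term of the statement, which we call $T_0$. By minimality
$$\int\zeta\,(j_u^\varrho-j_{u'}^\varrho)\le\eta\int_{\cB'}(j_u^\varrho+j_{u'}^\varrho)+\frac C\eta\int_{\cB'\setminus\cB_R}S_\zeta\,|u-u'|^2+T_0 .$$
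Now we average in $r$ and use \eqref{wall}.
\end{proof}

\begin{lem}\label{BV}
Let $a\in\Sigma$, $\Theta=1-\Phi_a(u)$ and $R\ge16$. For some $r\in[1,\sqrt R]$ the mollification $\Theta^*$ of $\Theta$ at scale $r$ satisfies
$$\int_{\cB_{R/2}}|\nabla\Theta^*|+r^{-1}|\Theta^*-\Theta|\le\frac C{\Lambda(R)}\int_{\cB_R}j_u^R .$$
\end{lem}

\begin{proof}
The left side is at most $Cr^{-1}\int_{\cB_{R/2}}\fint_{|Z|\le r}|\delta_Z\Theta|$. We have $|\Phi_a(p)-\Phi_a(q)|\le C(|p-q|^2+W(p)+W(q))$. So the integral of the left side against $r^{-2s}dr$ on $[1,\sqrt R]$ is at most $C\int_{\cB_R}j_u^R$, while this measure has mass at least $c\Lambda(R)$.
\end{proof}

\begin{prop}\label{dens}
Let $u$ be a global minimizer. Then $J(u,\cB_R)\le CR^d\Lambda(R)$ for $R\ge2$. Moreover there are universal $c_1$, $R_0$ such that for $a\in\Sigma$ and $R\ge R_0$
$$\fint_{\cB_R(X)}|u-a|\le c_1\quad\Longrightarrow\quad|u(X)-a|\le CR^{-2s}\le c_0 .$$
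\end{prop}

\begin{proof}
Take $X=0$ and set
$$I(R)=\fint_{\cB_R}|u-a|^2,\qquad\bar I(R)=\sup_{i\ge0}2^{-i/2}I(2^iR),\qquad\mathcal J(R)=\frac1{R^d\Lambda(R)}\int_{\cB_R}j_u^R .$$
Lemma \ref{glue} with $u'=a$, $\varrho=R$ and $\eta$ small gives $\mathcal J(R)\le\frac1{10}\mathcal J(8R)+C\bar I(R)$. Since $\mathcal J(R)\le CR$ and $\bar I(8R)\le3\bar I(R)$, iteration yields $\mathcal J(R)\le C\bar I(R)$. This contains the energy bound.

With $\Theta$ as in Lemma \ref{BV} we have $|u-a|^2\le C(W(u)+\Theta^2)$ and $\Theta\le C|u-a|^2$. That lemma and the Sobolev--Poincar\'e inequality for $\Theta^*$ give
$$I(R/2)\le C\bar I(R)^{\frac n{n-1}}+CR^{-1/2}\bar I(R).$$
So $\bar I(R/2)\le2^{-1/2}\bar I(R)$ whenever $\bar I(R)\le c$ and $R\ge C$.

If $c_1$ is small, the hypothesis gives $\bar I(2^{-i}R)\le c$ for a universal $i$. Iterating, we get $I(r)\le CR^{-1/2}$ at some radius $r\sim1$. Since $u$ is Lipschitz, $|u(0)-a|\le c_0$ if $R_0$ is large. After decreasing $c_1$ the same argument applies at all points of $\cB_{R/2}$, and we conclude by Lemma \ref{decay}.
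\end{proof}

The last result of this section is needed only for Theorem \ref{Tlow}. Notice that $A^{1/2s}$ is a norm, and let $\Per_A(E,\cdot)$ be the measure $A(\nu_E)^{1/2s}\,\mathcal H^d$ on $\p^*E$.

\begin{prop}\label{blow}
Assume that $W$ has exactly two wells, and let $u$ be a global minimizer. For some $R_k\to\infty$ the maps $u(R_k\,\cdot)$ converge in $L^1_{loc}$ to $a_+\chi_E+a_-\chi_{E^c}$, where $E$ minimizes $\Per_A$ in every ball.
\end{prop}

\begin{proof}
The energy bound and Lemma \ref{BV} give the convergence, with $E$ of locally finite perimeter. To a sequence of maps $u_k$ we associate, along a subsequence, the weak limit of the measures $R_k\Lambda(R_k)^{-1}j^\infty_{u_k}(R_kX)\,dX$. It does not change if the range $\infty$ is replaced by $\gamma R_k$ with $\gamma>0$ fixed. Suppose that minimizers $u_k$ and Lipschitz maps $u_k'$ have limit measures $\lambda_1,\lambda_2$ and limit sets $E_1,E_2$. By Lemma \ref{glue}, for concentric balls with any center and $\gamma\le\rho$,
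\be\label{limglue}
\lambda_1(\cB_\rho)\le\big((1+\eta)\lambda_2+\eta\lambda_1\big)(\overline\cB_{\rho+4\gamma})+\frac C{\eta\gamma}\big|(E_1\Delta E_2)\cap(\cB_{\rho+4\gamma}\setminus\cB_\rho)\big| .
\ee

For a planar layer, $j_G^\infty(X)=j(\xi\cdot X-b)$ where $j$ is the one-dimensional energy density of $g$. By Lemma \ref{decay}, $j\le C(1+|t|)^{-2s}$, and when $s=\frac12$ the product $|t|j(t)$ has a positive limit at $\pm\infty$. So $\sigma_0=\lim\Lambda(R)^{-1}\int_{-R}^Rj$ exists and is positive. Planar layers that converge to a half-space $H$ have limit measure $\sigma_0\Per_A(H,\cdot)$.

Let $\lambda$ be the limit measure of $u$. At a point of $\p^*E$ we apply \eqref{limglue} with $u_k'=u$, with $u_k$ planar layers converging to the tangent half-space, and with $\gamma=\eta\rho$. Dividing by $\rho^d$ and letting $\rho\to0$ and then $\eta\to0$, we find that the lower $d$-density of $\lambda$ is at least $\sigma_0A(\nu_E)^{1/2s}$. Hence $\lambda\ge\sigma_0\Per_A(E,\cdot)$.

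Next let $F$ be a polyhedron, let $d_F$ be its signed distance in the norm dual to $A^{1/2s}$, and let $u_k'(R_kX)=g(R_kd_F(X))$. Near interior points of the faces this is a planar layer. Everywhere $j^\infty_{u_k'}(R_kX)\le C(1+R_k|d_F(X)|)^{-2s}$, so the limit measure is carried by $\p F$ and does not charge the edges. Thus it equals $\sigma_0\Per_A(F,\cdot)$.

A competitor $F$ with $F\Delta E\Subset\cB_\rho$ can be approximated in $\cB_{2\rho}$ by polyhedra, in $L^1$ and with weak convergence of the measures $\Per_A$ (see \cite{Ma}). We apply \eqref{limglue} with $u_k=u$, pass to the limit in the polyhedra, and let $\eta,\gamma\to0$. This gives $\sigma_0\Per_A(E,\cB_\rho)\le\lambda(\cB_\rho)\le\sigma_0\Per_A(F,\overline\cB_\rho)$, which is the claim.
\end{proof}

\section{Estimates for the height function}

Let $\alpha=\frac18$. This section is devoted to the following result.

\begin{prop}\label{main}
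Let $u=u_k$ be global minimizers, each written in normalized coordinates, and let $R=R_k\to\infty$, $0<\beta=\beta_k\to0$. Assume that
\be\label{hyp}
\fint_{\cB_r}|u-g(t)|\le\beta(r):=\beta\,(r/R)^\alpha\qquad\mbox{for all }r\ge R .
\ee
Then there is an affine function $\varphi$ on $\R^d$, with universally bounded coefficients, such that along a subsequence
$$\fint_{\cB_{\rho R}}\big|u-g\big(t-\beta R\,\varphi(x/R)\big)\big|=o(\beta)\qquad\mbox{for every }\rho\ge1 .$$
\end{prop}

We drop the index $k$. The symbol $o(\cdot)$ refers to $k\to\infty$ with all other parameters fixed.

\smallskip
{\it Truncation.} Let $H_r=C_0(1+r\beta(r)^{1/n})$ and define $L$ by $\beta(L)=\beta_0$, with $C_0$ large and then $\beta_0$ small, both universal. Then $R/L=(\beta/\beta_0)^8\to0$, and $H_r\le r/2$ for $R\le r\le2L$. For such $r$ we claim that
\be\label{col}
|u(x,t)-a_\pm|\le C|t|^{-2s}\le c_0\qquad\mbox{if }|x|\le r,\quad H_r\le\pm t\le3L .
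\ee
Indeed, with $r'=\max\{r,|t|\}$, the mean of $|u-a_\pm|$ in $\cB_{|t|/2}(x,t)$ is at most $C(r'/|t|)^n\beta(r')+C|t|^{-2s}\le C(C_0^{-1}+\beta_0)$, and Proposition \ref{dens} applies.

Define
$$v=g+\kappa\,(u-g),\qquad\kappa(x,t)=\kappa_0(|x|-L)\,\kappa_0(|t|/L-1),$$
and let $h,w,\ell$ refer to the slices of $v$. By \eqref{col}, for $x\in B_r$ the integrand defining $h(x)$ vanishes when $|t|\ge H_r$. Hence for $R\le r\le2L$ and $x\in B_r$
\be\label{hb}
|h|+\ell\le CH_r,\qquad\|v(x)-g\|_{L^1}\le C(H_r+\Lambda(L)),\qquad\fint_{B_r}|h|\le Cr\beta(r).
\ee
In particular $|h|+\ell=o(R)$ in $B_{\rho R}$ for fixed $\rho$, and $|h|+\ell\le Cr$ in $B_r$ for all $r\ge R$.

We have $|\delta_Zv|\le|\delta_Zu|+|\delta_Zg|+C|\delta_Z\kappa|$ and $\int|\delta_Z\kappa|^2dX\le CL^d\min\{|Z|^2,|Z|,L\}$. Where $0<\kappa<1$, either $L\le|x|\le L+1$ or $W(v)\le CL^{-4s}$. The energy bounds for $u$ and $g$ therefore give $\cE(v)\le J(v,\cB_{3L})\le CL^d\Lambda(L)$. By \eqref{Q0} and \eqref{slice}, for $r\ge R$
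\be\label{E}
E(r):=\frac1{r^d\Lambda(r)}\int_{B_r}e_v^r+\frac1{r^{d+2}}\int_{B_r}h^2\le C(1+L/r)^{d+1}.
\ee

We call $\tilde v\in g+H^s(\R^n)$ a \emph{competitor} if $\tilde v(x)=v(x)$ outside $B_{\rho R}$ for some fixed $\rho$, and each slice $\tilde v(x)$ is an average of translates of $v(x)$ and of $g$ by at most $R$.

\begin{lem}\label{almost}
Competitors satisfy $\cE(v)\le\cE(\tilde v)+o(\beta^2R^d\Lambda(R))$.
\end{lem}

\begin{proof}
Let $\psi=\tilde v-v$ and $f=u-v=(1-\kappa)(u-g)$. By minimality and density,
$$0\le\frac12\int A|\hat\psi|^2+\int W(u+\psi)-W(u)-\nabla W(u)\cdot\psi .$$
On the other hand $\cE(\tilde v)-\cE(v)=\frac12\int A|\hat\psi|^2+\int W(v+\psi)-W(v)+\cL v\cdot\psi$, and $\cL v=-\nabla W(u)-\cL f$. Subtracting,
$$\cE(v)-\cE(\tilde v)\le C\int(|f|+|\cL f|)\,|\psi| .$$
For $|x|\le L/2$ we have $|\delta_Z\kappa|\le C\min\{1,|Z|/L\}$ and $|\cL\kappa|\le CL^{-2s}$. Also $u-g$ is bounded and Lipschitz, and $|\cL(u-g)|\le C|u-g|$. Hence
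$$|\cL f|\le C|f|+C|\cL\kappa|+\int|\delta_Z\kappa|\,|\delta_Z(u-g)|\,K\,dZ\le C|f|+C\Lambda(L)/L .$$
By \eqref{col}, $|f|\le CL^{-2s}\le C\Lambda(L)/L$ when $|t|\le3L$. By \eqref{hb} and Lemma \ref{decay},
$$\int|\psi|\,dt\le C(R+\Lambda(L)),\qquad\int_{|t|\ge3L}|\psi|\,dt\le CRL^{-2s}.$$
Since $\Lambda(L)\le C\Lambda(R)(L/R)^{1/4}$, the total error is at most $C(\rho)R^d\Lambda(R)(R/L)^{1/2}$, and $(R/L)^{1/2}=C\beta^4$.
\end{proof}

In the next four lemmas $\eps=\eps_k$ is any sequence such that
\be\label{eps}
\eps\ge\beta,\qquad E(r)\le\eps^2(r/R)^{2\alpha}\quad\mbox{for all }r\ge R,
\ee
and we measure energies in the unit
$$\cN=\eps^2R^d\Lambda(R).$$
By concavity of $\Lambda$ and Proposition \ref{coer}, $\ell\le Cr\Lambda(r)^{-1}\cV(v(x))$ whenever $\ell\le r$. So \eqref{hb} implies
\be\label{ell}
\fint_{B_r}\ell\le CrE(r)\quad\mbox{for }r\ge R,\qquad\fint_{B_{\rho R}}\ell=o(\eps^2R)\quad\mbox{for fixed }\rho .
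\ee

\smallskip
{\it Long range interactions.} Let $\{f\}_r=\big\||f|\big\|_r$. This norm dominates $\|f\|_r$, it is nonincreasing in $r$, and $r\{f\}_r^2$ is nondecreasing. We say that $f=f_k$ is \emph{tame} if
$$\fint_{B_r}\{f(x)\}_r^2\,dx\le C\eps^2r\,(r/R)^{2\alpha}\qquad\mbox{for all }r\ge R,$$
with $C$ independent of $k$. By \eqref{norms} and \eqref{gb},
\be\label{tame}
\{g_b-g\}_r^2\le Cb^2/r,\qquad\{v(x)_b-g\}_r^2\le C\big((h^2+b^2)/r+\ell\big).
\ee
Thus $v-g$ is tame by \eqref{eps} and \eqref{ell}.

Let $f_1,f_2$ be tame, with $f_1(x)=0$ outside $B_{\rho R}$, and fix $\gamma>0$. The pairs with $|z|\ge\gamma R$ contribute to $Q_0(f_1)$ at most $C\eps^2R^{d+1-2s}=o(\cN)$. So
\be\label{T1}
Q_0(f_1)=c\iint_{|z|\le\gamma R}\|\delta_zf_1(x)\|_{|z|}^2|z|^{-d-2s}dzdx+o(\cN).
\ee
If in addition the supports of $f_1$ and $f_2$ in the $x$ variable are at distance at least $\gamma R$, then
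\be\label{T2}
Q(f_1,f_2)=o(\cN).
\ee
Indeed, in this case $2Q(f_1,f_2)=-\iint K(X-Y)f_1(X)\cdot f_2(Y)$. Using $K\le C|Z|^{-n-2s}$ and a dyadic decomposition in $y$, we bound this by
\begin{align*}
C\iint\frac{\{f_1(x)\}_{|x-y|}\{f_2(y)\}_{|x-y|}}{|x-y|^{d+2s}}\,dxdy
&\le C\eps R^{d+\frac12}\sum_{r=2^iR,\ i\ge0}\eps\,r^{\frac12-2s}(r/R)^\alpha\\
&\le C\eps^2R^{d+1-2s}.
\end{align*}

\begin{lem}[Compactness]\label{comp}
The functions $h(R\,\cdot)/(\eps R)$ are precompact in $L^2_{loc}(\R^d)$.
\end{lem}

\begin{proof}
They are bounded in $L^2_{loc}$ by \eqref{eps}. Fix $\rho$. By \eqref{ye},
$$\int_1^{\sqrt R}r^{-2s}\int_{B_{(\rho+1)R}}\fint_{|z|\le r}\Psi(\delta_zh/r)\,dzdxdr\le C\int_{B_{(\rho+1)R}}y_h^R\le C(\rho)\cN .$$
Hence, by Jensen's inequality, the mollification $h^*$ of $h$ at some scale $r\in[1,\sqrt R]$ satisfies
$$\int_{B_{(\rho+1)R}}\Psi(|\nabla h^*|)+\Psi\big((h-h^*)/r\big)\le C(\rho)\eps^2R^d .$$
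By convexity, $\int_{B_{\rho R}}\Psi(\delta_zh^*/|z|)$ obeys the same bound for $|z|\le R$. Since $p^2\le(2+|p|)\Psi(p)$ and $|h|\le R$ in the region considered,
$$\int_{B_{\rho R}}|\delta_zh^*|^2\le C(\rho)\eps^2R^{d+1}|z|,\qquad\int_{B_{\rho R}}|h-h^*|^2\le C(\rho)\eps^2R^{d+\frac32}.$$
We conclude by the Kolmogorov--Riesz theorem.
\end{proof}

\begin{lem}[Flattening]\label{flatten}
Fix $\gamma\in(0,1]$, let $\varrho=\gamma R$, and let $\rho=\rho_k\ge1$ be bounded. There is a competitor $\tilde v$ with $\tilde v(x)=g$ in $B_{\rho R}$ and $\tilde v(x)=v(x)$ outside $B_{\rho R+6\varrho}$, such that $\tilde v-g$ is tame and for every $U\subset\R^d$
$$\int_Ue_{\tilde v}^\varrho\le C\int_{U+B_{2\varrho}}e_v^\varrho+C\frac{\Lambda(R)}{\varrho^2}\int_{B_{(\rho+3)R}}h^2+o(\cN),$$
with $C$ universal.
\end{lem}

\begin{proof}
First we cut off the height. Let $\chi$ be a cutoff with $\chi=0$ in $B_{\rho R+\varrho}$, $\chi=1$ outside $B_{\rho R+2\varrho}$ and $|\nabla\chi|\le C/\varrho$. Let $\bar v$ be given by Lemma \ref{build} for the function $\chi h$. From $\delta_z(\chi h)=\chi(x+z)\delta_zh+h\,\delta_z\chi$ we get
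$$y_{\chi h}^\varrho\le Cy_h^\varrho+C\Lambda(R)\varrho^{-2}h^2\,\chi_{B_{(\rho+3)R}} .$$
By Lemma \ref{build} and \eqref{ye}, $\bar v$ satisfies the desired inequality.

Next we join $\bar v$ to $v$ across a shell of unit width. Let
$$\tilde v=\zeta\bar v+(1-\zeta)v,\qquad\zeta=\kappa_0(|x|-r),\quad r\in[\rho R+4\varrho,\rho R+5\varrho].$$
This is a competitor, and $\tilde v-g$ is tame by \eqref{tame}. We have
$\delta_z\tilde v=\zeta(x+z)\delta_z\bar v+(1-\zeta(x+z))\delta_zv+(\bar v-v)\,\delta_z\zeta$.
Together with \eqref{Vup} this gives
$$e_{\tilde v}^\varrho\le C\big(e_{\bar v}^\varrho+e_v^\varrho+S_\zeta\,\|\bar v(x)-v(x)\|^2\big).$$
The function $S_\zeta$ is supported in $\{3\varrho\le|x|-\rho R\le7\varrho\}$. Near this set $\chi=1$, so there $\|\bar v(x)-v(x)\|^2\le C(y_h^1+\ell)$ by Lemma \ref{build}. By \eqref{wall}, \eqref{ye} and \eqref{ell} we can choose $r$ so that
$$\int S_\zeta\,\|\bar v(x)-v(x)\|^2dx\le C\frac{\Lambda(R)}{\varrho}\big(O(\cN)+o(\eps^2R^{d+1})\big)=o(\cN).\qedhere$$
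\end{proof}

\begin{lem}[The height controls the excess]\label{cacc}
If $h(R\,\cdot)/(\eps R)\to0$ in $L^2_{loc}$, then $E(R)=o(\eps^2)$.
\end{lem}

\begin{proof}
Fix $\gamma$ small and let $\varrho=\gamma R$. By \eqref{eps} we can choose $\rho\in[2,3]$ so that the integral of $e_v^\varrho$ over $\{||x|-\rho R|\le16\varrho\}$ is at most $C\gamma\cN$. Let $v_1,v_2$ be given by Lemma \ref{flatten} for $\rho$ and $\rho+7\gamma$. With $U=\{||x|-\rho R|\le14\varrho\}$,
\be\label{ann}
\int_Ue_{v_1}^\varrho+e_{v_2}^\varrho\le C\gamma\cN+o(\cN).
\ee
We split $v-g$ into the tame pieces
$$f_1=v-v_1,\qquad f_2=v_1-v_2,\qquad f_3=v_2-g .$$
The supports of $f_1$ and $f_3$ are at distance at least $\varrho$, so $Q(f_1,f_3)=o(\cN)$ by \eqref{T2}. The piece $f_2$ is supported in $\{0\le|x|-\rho R\le13\varrho\}$, so $Q(f_2)\le C\gamma\cN+o(\cN)$ by \eqref{Q0}, \eqref{T1} and \eqref{ann}.

Lemma \ref{almost} for $v_1=g+f_2+f_3$ gives
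$$Q(f_1)+\int_{B_{\rho R}}\cV(v(x))\le-2Q(f_1,f_2)-2Q(f_1,f_3)+\int_U\cV(v_1(x))+o(\cN).$$
Since $-2Q(f_1,f_2)\le\frac12Q(f_1)+2Q(f_2)$, the left side is at most $C\gamma\cN+o(\cN)$. As $f_1=v-g$ for $x\in B_{2R}$, \eqref{Q0} gives $\int_{B_R}e_v^R\le C\gamma\cN+o(\cN)$. Finally we let $\gamma\to0$.
\end{proof}

\begin{lem}[Harmonic limit]\label{harm}
If $\eps\to0$ and $h(R\,\cdot)/(\eps R)\to\varphi$ in $L^2_{loc}$, then $\varphi$ is harmonic.
\end{lem}

\begin{proof}
Let $\phi_0\in C_c^\infty(B_{\rho-2})$ and $\phi(x)=\eps R\,\phi_0(x/R)$. In this proof constants may depend on $\phi_0$ and $\rho$. We will show that
\be\label{goal}
\int\varphi\,\triangle\phi_0\le\int|\nabla\phi_0|^2 .
\ee
Applying this to small positive and negative multiples of $\phi_0$ gives the lemma.

\smallskip
{\it Step 1: vertical shifts.} For $\tau\in[0,1]$ let $v^\tau(x,t)=v(x,t-\tau\phi(x))$. This is a competitor, its slices have the same $\cV$ as those of $v$, and $v^\tau-g$ is tame by \eqref{tame}. Let $\tilde v$ be given by Lemma \ref{flatten} with $\gamma=1$, and set $f^\tau=v^\tau-\tilde v$. By Lemma \ref{almost} and \eqref{T2},
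$$Q(f^1)-Q(f^0)=\cE(v^1)-\cE(v)-2Q(v^1-v,\tilde v-g)\ge-o(\cN).$$
The regularity of $u$ and $g$ shows that $f^\tau\in H^{3/2}(\R^n)$ and that $\tau\mapsto f^\tau$ is differentiable in $H^s$. By the mean value theorem there is $\tau$ such that $f=f^\tau$ and $V=g+f$ satisfy
\be\label{fv}
Q(f,\phi\,V_t)\le o(\cN).
\ee
Here we used that $V=v^\tau$ for $x\in B_{\rho R}$. We claim that
\be\label{fb}
Q_0(f)\le C\cN,\qquad\int[f(x)]^2dx\le CR^d\Lambda(R),\qquad\|f\|^2_{L^2(\R^n)}\le CR^{d+1}.
\ee
The last two bounds follow from \eqref{gb}, \eqref{hb} and Proposition \ref{coer}, since $f$ is a difference of competitors. For the first, note that
$$\|\delta_zv^\tau(x)\|_{|z|}\le\|\delta_zv(x)\|_{|z|}+|\delta_z\phi|\,\|v_t(x)\|_{|z|},\qquad\|v_t(x)\|^2_{|z|}\le\frac C{1+|z|}+C\frac{[w]_{|z|}^2}{|z|^2}.$$
Thus $e_{v^\tau}^R\le Ce_v^R+C\eps^2\Lambda(R)$, and we use Lemma \ref{flatten} and \eqref{T1}.

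\smallskip
{\it Step 2: removing the anisotropy.} Let $Q'=Q-Q_0$ and $D'=D-D_0$. We show that $Q'(f,\phi V_t)=o(\cN)$, treating separately the two terms of $V_t=g'+f_t$. Fix $\eta>0$.

By \eqref{Q0}, $Q_0(\phi g')\le C\cN$. Since $\widehat{g'}$ is bounded,
$$\int\frac{|\xi'|^2}{|\xi|^2}D_0\,|\widehat{\phi g'}|^2d\xi\le C\int|\xi'|^{1+2s}|\hat\phi|^2d\xi'=C\eps^2R^{d+1-2s}.$$
So Lemma \ref{symb} and the Cauchy--Schwarz inequality give $|Q'(f,\phi g')|\le C\eta\cN+o(\cN)$.

For the second term we write $Q'(f,\phi f_t)$ as a double integral over frequencies $\xi$ and $\tilde\xi=\xi+(\theta,0)$. Exchanging them and conjugating replaces $D'(\xi)$ by $-D'(\tilde\xi)$, because $\p_t$ is antisymmetric. Hence
$$|Q'(f,\phi f_t)|\le C\iint|\hat\phi(\theta)|\,|\xi_n|\,|D'(\xi)-D'(\tilde\xi)|\,|\hat f(\xi)|\,|\hat f(\tilde\xi)|\,d\xi d\theta .$$
By symmetry we may restrict to $|\tilde\xi'|\le|\xi'|$, and then $D_0\le D_0(\xi)$ on the segment from $\xi$ to $\tilde\xi$. By subadditivity $D_0(\xi)^{1/2}\le D_0(\tilde\xi)^{1/2}+|\theta|^s$. Lemma \ref{symb} now gives
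$$|\xi_n|\,|D'(\xi)-D'(\tilde\xi)|\le|\theta|\,D_0(\xi)^{1/2}\big(\eta|\xi_n|^s+C_\eta D_0(\tilde\xi)^{1/2}+C_\eta|\theta|^s\big).$$
Since $\int|\theta|^{1+p}|\hat\phi|\,d\theta=C\eps R^{-p}$ for $p\ge0$, we obtain from \eqref{fb}
$$|Q'(f,\phi f_t)|\le C\eps\cN^{1/2}\Big(\eta\,(R^d\Lambda(R))^{1/2}+C_\eta\cN^{1/2}+C_\eta R^{\frac{d+1}2-s}\Big)\le C\eta\cN+o(\cN).$$
As $\eta$ is arbitrary, \eqref{fv} holds with $Q_0$ in place of $Q$.

\smallskip
{\it Step 3: the isotropic form.} We have $\langle\delta_zV,\delta_zV_t\rangle_{|z|}=0$. So by \eqref{Q0}, $Q_0(f,\phi V_t)$ is a positive multiple of
$$\mathcal I=\iint\delta_z\phi(x)\,\langle\delta_zV(x),V_t(x)\rangle_{|z|}\,|z|^{-d-2s}dzdx ,$$
and the integrand is symmetric in the two points $x$, $x+z$. For $|z|>R$ we may therefore restrict to $x\in\operatorname{supp}\phi$, at the cost of a factor $2$ in absolute value. Then in all cases $x\in B_{\rho R}$, where
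$$V(x)=g_{\bar h(x)}+\bar w(x),\qquad\bar h=h+\tau\phi,$$
and $\bar w(x)$ is a translate of $w(x)$. We insert $V_t=g'_{\bar h}+\bar w_t$ and use $|\delta_z\phi|\le C\eps\min\{|z|,R\}$, the Cauchy--Schwarz inequality and \eqref{fb}. By \eqref{norms} and Proposition \ref{coer}, the term $\bar w_t$ contributes at most
$$C\eps\,\cN^{1/2}\Big(\int_{B_{\rho R}}[w]^2\Big)^{1/2}\le C\eps\cN .$$
The term $g'_{\bar h}$ contributes $o(\cN)$ in the region $|z|>R$, and at most $C\eta^{1-s}\cN$ in the region $|z|<\eta$, for any $\eta\in(0,1)$.

It remains to treat $\eta\le|z|\le R$. Let $r=1+|z|$ and
$$b_z(x)=\langle\bar w(x),g'_{\bar h(x)}\rangle_{|z|},\qquad p_r(x)=\min\{1,\ell(x)/r\}.$$
Since $\widehat{g'}$ is bounded and $g'\in H^1$,
\be\label{mom}
\int\mu(|z|\xi)\,|\xi|^i\,|\widehat{g'}|^2d\xi\le Cr^{-1-i}\qquad\mbox{for }i=0,1,2 .
\ee
Moreover $|\langle\bar w,g_b'\rangle_{|z|}|\le C$ for all $b$, because $\bar w$ is bounded and $g'\in L^1$. These two facts give $b_z^2\le Cp_r$ and, distinguishing the cases $\ell(x+z)\ge r$ and $\ell(x+z)<r$,
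$$\big|\langle\bar w(x+z),g'_{\bar h(x)}-g'_{\bar h(x+z)}\rangle_{|z|}\big|\le C\big(p_r(x+z)+\Psi(\delta_z\bar h/r)\big).$$
From \eqref{mom} we also get
$$\langle g_b-g,g'\rangle_{|z|}=-\int\mu(|z|\xi)\frac{\sin b\xi}\xi|\widehat{g'}|^2d\xi=-b\,\|g'\|_{|z|}^2+O(\Psi(b/r)).$$
Altogether
\be\label{exp}
\langle\delta_zV(x),g'_{\bar h(x)}\rangle_{|z|}=-\|g'\|_{|z|}^2\,\delta_z\bar h+\delta_zb_z+O\big(\Psi(\delta_z\bar h/r)+p_r(x+z)\big).
\ee

By \eqref{dr}, $\int p_r\,r^{1-d-2s}dz\le C\cV(v(x))$. Also $\Psi(\delta_z\bar h/r)\le C\Psi(\delta_zh/r)+C\eps^2$. So by \eqref{ye} the error term in \eqref{exp} contributes to $\mathcal I$ at most $C_\eta\eps\cN$.

In the other two terms we move $\delta_z$ onto $\phi$, using
$$\int\delta_z\phi\,\delta_zF\,dx=-\int F\,(\delta_z\phi+\delta_{-z}\phi)\,dx,\qquad\delta_z\phi+\delta_{-z}\phi=D^2\phi\,z\cdot z+O\big(\eps|z|^3R^{-2}\big).$$
The term $\delta_zb_z$ contributes at most
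$$C_\eta\eps\int_{B_{\rho R}}\int_{|z|\le R}p_r^{1/2}\,\frac rR\,r^{1-d-2s}dzdx\le C_\eta\eps\,\cN^{1/2}R^{\frac{d+1}2-s}=o(\cN).$$
Since $\int_{B_{\rho R}}|\bar h|\le C\eps R^{d+1}$, the first term of \eqref{exp} contributes
$$a_\eta\int\bar h\,\triangle\phi\,dx+O(\eps^2R^{d+1-2s}),\qquad a_\eta=\frac1d\int_{\eta\le|z|\le R}\|g'\|_{|z|}^2|z|^{2-d-2s}dz .$$
Here $a_\eta\sim\Lambda(R)$ uniformly in $\eta$, because $\|g'\|_{|z|}^2\sim1/r$. We divide the inequality $\mathcal I\le o(\cN)$ by $\eps^2R^da_\eta$, and let $k\to\infty$ and then $\eta\to0$. Since $\tau\le1$, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\eps$ be the least number satisfying \eqref{eps}. It is finite by \eqref{E}. We claim that $\eps/\beta$ is bounded.

If not, along a subsequence $\eps/\beta\to\infty$, and there are $R'\ge R$ with $E(R')\ge\frac12\eps'^2$, where $\eps'=\eps(R'/R)^\alpha$. Then $E(R')/\beta(R')^2\to\infty$, and \eqref{E} forces $R'/L\to0$, that is $\beta(R')\to0$. We replace $(R,\beta,\eps)$ by $(R',\beta(R'),\eps')$. This changes neither $L$ nor $v$, and \eqref{hyp}, \eqref{eps} still hold. By \eqref{hb}, $h(R\,\cdot)/(\eps R)\to0$ in $L^1_{loc}$, hence in $L^2_{loc}$ by Lemma \ref{comp}. Lemma \ref{cacc} now contradicts $E(R)\ge\frac12\eps^2$.

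By the claim $\eps\to0$. By Lemmas \ref{comp} and \ref{harm}, a subsequence of $h(R\,\cdot)/(\beta R)$ converges in $L^2_{loc}$ to a harmonic function $\varphi$. By \eqref{hb}, $\fint_{B_\rho}|\varphi|\le C\rho^{1+\alpha}$ for $\rho\ge1$, with $C$ universal. So $\varphi$ is affine with universally bounded coefficients. Finally $u=v$ in $\cB_{\rho R}$, and with $b=\beta R\varphi(x/R)$
$$\int_{-\rho R}^{\rho R}|v(x)-g_b|\,dt\le C|h-b|+(2\rho R\,\ell)^{1/2}.$$
By \eqref{ell} the mean of the right side over $B_{\rho R}$ is $o(\beta R)$.
\end{proof}

\section{Improvement of flatness}

We return to the original coordinates. The flatness of $u$ from scale $R$ upward is
$$\cF(R)=\inf_G\ \sup_{r\ge R}\ (R/r)^\alpha\fint_{\cB_r}|u-G|,$$
where $G$ ranges over the planar layers.

\begin{thm}[Improvement of flatness]\label{IF}
There are universal constants $\theta\in(0,1)$, $\beta_1>0$ and $R_1$ with the following property. If $u$ is a global minimizer with $\dist(u(0),\Sigma)>c_0$, and $\cF(R)\le\beta_1$ for some $R\ge R_1$, then
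$$\cF(\theta R)\le\tfrac12\cF(R).$$
\end{thm}

No lower bound on $\cF(R)$ in terms of $R$ is required. For this reason the main results follow directly.

\begin{proof}[Proof of Theorem \ref{TM}]
By \eqref{flat}, $u$ takes values near both $a_-$ and $a_+$. After a translation, which preserves \eqref{flat}, we may assume that $\dist(u(0),\Sigma)>c_0$. Testing with the planar layer with normal $\nu_k$, we get $\cF(\gamma l_k)\le o(1)\gamma^{-n}+C\gamma^\alpha$ for $\gamma\in(0,1)$. This is less than $\beta_1$ if $\gamma$ is small and $k$ is large.

We iterate Theorem \ref{IF} from $\gamma l_k$ until the radius falls in $[\theta R_1,R_1)$. The number of steps tends to infinity with $k$, so $\cF(R_1)=0$. Thus $u$ is a limit in $L^1_{loc}$ of planar layers. It is not constant, hence it is a planar layer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tscalar}]
Redefine $W$ outside $[-1,1]$ by its second order Taylor polynomials at $\pm1$. By truncation $u$ is still a global minimizer, and layers take values in $[-1,1]$. There exists an increasing layer $g$, and by the sliding method it is the only one up to translations, see \cite{PSV,CS}. The nonnegative function $g'$ is the ground state of the linearized operator, so it spans the kernel. Thus (H1) holds, and (H2) is void.

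In $\cB_{l_k}$ the function $u$ has constant sign on each side of the slab, and $\fint_{\cB_{l_k}}W(u)\to0$ by Proposition \ref{dens}. If the two signs differ along a subsequence, then \eqref{flat} holds and Theorem \ref{TM} applies. Otherwise Proposition \ref{dens} shows that $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tlow}]
A set that minimizes $\Per_A$ in every ball is empty, the whole space or a half-space. In case a) this is Simons' theorem \cite{Sim}. In case b) the norm $A^{1/2s}$ is smooth and uniformly elliptic, and the statement holds for all such norms when $n\le3$, see \cite{SSA,Si}. We apply this to the set $E$ of Proposition \ref{blow}. If $E$ is empty or the whole space, $u$ is constant by Proposition \ref{dens}. If $E$ is a half-space, then \eqref{flat} holds when $l_k/R_k\to\infty$ slowly enough, and we use Theorem \ref{TM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IF}]
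Let $\theta$ be a small universal constant, fixed below, and suppose that no $\beta_1,R_1$ work. Then there are minimizers $u_k$ and radii $R=R_k\to\infty$ with $\cF(R)\to0$ and $\cF(\theta R)>\frac12\cF(R)$. Since $\cF(\theta R)\le\theta^{-n}\cF(R)$, we have $\cF(R)>0$.

Choose $G=g(\xi\cdot X-b)$ for which the supremum in the definition of $\cF(R)$ is at most $2\cF(R)$. Then $b=o(R)$. Otherwise $u$ would be close in the mean to $a_+$ or $a_-$ in a ball $\cB_{cR}$, and Proposition \ref{dens} would contradict the assumption on $u(0)$. After a translation by $o(R)$ and a passage to normalized coordinates, $G=g(t)$ and \eqref{hyp} holds with $\beta=C\cF(R)$.

Let $\varphi(x)=p\cdot x+q$ be given by Proposition \ref{main}. By \eqref{normal}, $\lambda:=A(-\beta p,1)^{-1/2s}=1+O(\beta^2)$, and
$$G'=g\big(\lambda\,(t-\beta\,p\cdot x-\beta Rq)\big)$$
is a planar layer. Since $tg'(t)$ is bounded, $G'$ differs from $g(t-\beta R\varphi(x/R))$ by $O(\beta^2)$ uniformly. So $\fint_{\cB_r}|G'-G|\le C\beta$ for all $r\ge R$, by \eqref{gb}. Back in the original coordinates, along a subsequence,
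$$\fint_{\cB_r}|u-G'|\le C\cF(R)\,(r/R)^\alpha\quad\mbox{for }r\ge R,\qquad\fint_{\cB_R}|u-G'|=o(\cF(R)),$$
with $C$ universal. Therefore $\cF(\theta R)\le(C\theta^\alpha+o(1))\,\cF(R)$. This is a contradiction once $C\theta^\alpha\le\frac14$.
\end{proof}

\end{document}
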